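\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=3.2cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}

\newcommand{\x}{\mathbf{x}}
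\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bsi}{\boldsymbol{\sigma}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{\mathrm{t}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{Shapes of tangent lattices on toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We combine the determinant method with bounds for Hecke operators to find the limiting distribution of the tangent lattices at rational points of bounded height on every smooth split toric Fano variety over the rationals.
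\end{abstract}


\maketitle

\thispagestyle{empty}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be a smooth projective split toric variety of dimension $n\geq 2$ over $\QQ$, with open torus $V^\circ$, and let $\bv_1,\dots,\bv_r\in\ZZ^n$ be the primitive generators of the rays in its fan. The fan gives $V$ a smooth model over $\ZZ$. Fix a continuous Riemannian metric on $V(\RR)$. The fibre of the tangent bundle at $t\in V(\QQ)=V(\ZZ)$ is then a Euclidean lattice $\cT_t$ of rank $n$, and $H(t)=1/\det(\cT_t)$ is an anticanonical height. For $N_V(B)=\#\{t\in V^\circ(\QQ):H(t)\leq B\}$, the work of Batyrev and Tschinkel \cite{BT} establishes Manin's prediction
$$
N_V(B)\sim cB(\log B)^{r-n-1},
$$
as $B\to\infty$, with $c>0$.

The height only sees the determinant of $\cT_t$. Peyre \cite{peyre} proposed to study its slopes as well, and to call a point free when $\cT_t$ is not too skew. Browning, Horesh and Wilsch \cite{BHW} took up the finer problem of how the shapes of tangent lattices are distributed, and solved it for Grassmannians. For $\PP^n$ the answer is contained in a theorem of Schmidt \cite{schmidt}. The equidistribution theorem behind \cite{BHW} is due to Horesh and Karasik \cite{HK}, and Di \cite{di} has recently extended it to number fields. In all of these cases the variety is homogeneous, and one is counting in an orbit of an arithmetic group. As far as we know, the distribution has not been found even for the blow-up of $\PP^2$ at a point.

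We shall solve the problem for split toric Fano varieties of any dimension and any Picard rank. Write $|\bal|=\alpha_1+\dots+\alpha_r$ for $\bal\in\RR^r$, and put
$$
\Delta=\left\{\bal\in\RR_{\geq 0}^r:\alpha_1\bv_1+\dots+\alpha_r\bv_r=\mathbf{0},~|\bal|=1\right\}.
$$
This polytope consists of the movable curve classes of anticanonical degree $1$. We give it the Lebesgue measure of its affine hull. Let $\cW$ be the finite set of non-zero proper subspaces of $\QQ^n$ that are spanned by some of the $\bv_i$, and set
$$
\psi_W(\bal)=\frac{\dim W}{n}|\bal|-\sum_{\bv_i\in W}\alpha_i .
$$
We call $\bal$ {\em stable} if $\psi_W(\bal)>0$ for all $W\in\cW$, and {\em unstable} if $\psi_W(\bal)<0$ for some $W\in\cW$. (These are the inequalities that govern slope stability of the tangent bundle; cf.\ \cite{HNS}.) Let $\kappa(V)$ be the proportion of $\Delta$ that is stable.

Let $\cL_n=\SL_n(\RR)/\SL_n(\ZZ)$ be the space of lattices of determinant $1$ in $\RR^n$, with invariant probability measure $\mu$, and write $[\Lambda]=\det(\Lambda)^{-1/n}\Lambda$. A function on $\cL_n$ that is invariant under the orthogonal group can be evaluated at $[\cT_t]$.

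\begin{theorem}\label{t:toric}
Assume that $V$ is Fano or, more generally, that almost every point of $\Delta$ is stable or unstable. Let $\phi:\cL_n\to\RR$ be continuous, compactly supported and invariant under the orthogonal group. Then
$$
\lim_{B\to\infty}\frac{1}{N_V(B)}\sum_{\substack{t\in V^\circ(\QQ)\\ H(t)\leq B}}\phi([\cT_t])=\kappa(V)\int_{\cL_n}\phi\,\d\mu .
$$
\end{theorem}

Thus a proportion $\kappa(V)$ of the tangent lattices is equidistributed and the rest escape to the cusp. We shall see in \S\ref{s:toric} that $\kappa(V)=1$ only for $V=\PP^n$. The blow-up of $\PP^n$ at a point has $\kappa(V)=1/n^2$, while the del Pezzo surface of degree $6$ has $\kappa(V)=7/16$.

Theorem \ref{t:toric} will be deduced from a result in which a single integer varies. Given a lattice $\Lambda\subset\RR^n$, a primitive vector $\bla$ in the dual lattice $\Lambda^*$, and $m\in\NN$, put
$$
\Lambda(m)=\{\bu\in\Lambda: \bla.\bu\equiv 0 \bmod m\}.
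$$
We write $s_i$ for the successive minima and $\|\cdot\|$ for the Euclidean norm.

\begin{theorem}\label{t:main}
Let $n\geq 2$, let $C,\delta>0$ and let $\phi:\cL_n\to\RR$ be smooth and compactly supported. Let $M\geq 3$, let $\Lambda\in\cL_n$, let $\bla\in\Lambda^*$ be primitive and let $h\in\NN$. Assume that $\|\bla\|\leq M^C$, $h\leq M^C$ and
\begin{equation}\label{eq:hyp}
s_n(\Lambda)\leq M^{1/n-\delta},\qquad s_1(\Lambda\cap\bla^\perp)\geq M^{1/n+\delta}.
\end{equation}
Then
$$
\sum_{\substack{m\leq M\\ \gcd(m,h)=1}}\left(\phi([\Lambda(m)])-\int_{\cL_n}\phi\,\d\mu\right)\ll_{n,C,\delta,\phi}\frac{M}{\sqrt{\log\log M}}.
$$
\end{theorem}

Since $\Lambda\cap\bla^\perp\subset\Lambda(m)\subset\Lambda$, the lattices $[\Lambda(m)]$ with $m\asymp M$ leave every compact set if either quantity in \eqref{eq:hyp} lies on the other side of $M^{1/n}$ by a power of $M$. Both thresholds are therefore sharp.

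A second consequence concerns Kronecker sequences on expanding horospheres. For $\bxi\in\RR^{n-1}$ and $R>0$, let
$$
\Gamma(\bxi,R)=\left\{\left(R^{n-1}(z_0+\bxi.\z),R^{-1}\z\right):(z_0,\z)\in\ZZ\times\ZZ^{n-1}\right\}\in\cL_n .
$$

\begin{theorem}\label{t:kron}
Let $n\geq 2$ and $\nu>0$. Assume that $|z_0+\bxi.\z|\gg_\ve\|\z\|^{1-n-\ve}$ for every $\ve>0$ and all $(z_0,\z)\in\ZZ^n$ with $\z\neq\mathbf{0}$. Then the lattices $\Gamma(m\bxi,M^\nu)$, for $1\leq m\leq M$, become equidistributed in $\cL_n$ as $M\to\infty$.
\end{theorem}

By the subspace theorem this applies whenever $1,\xi_1,\dots,\xi_{n-1}$ are algebraic and linearly independent over $\QQ$. When $n=2$, Marklof and Str\"ombergsson \cite{MS} obtained the conclusion for almost all $\xi$, and for explicit $\xi$ if $\nu<1/2$. Very recently Hille \cite{hille} has settled the case $n=2$ and $\nu=1$, under a weaker Diophantine hypothesis and for unbounded test functions, and has deduced that $\xi k^2$ has Poissonian pair correlation modulo $1$.

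The outer structure of our proof of Theorem \ref{t:main} is that of Hille's argument, and for $n=2$ we claim little novelty in it. One extracts small prime factors from $m$ with a Tur\'an--Kubilius weight. Each prime $p$ selects a single branch of a Hecke correspondence, which is given by the reduction modulo $p$ of the coordinate vector $\bk$ of $\bla$ in a short basis. One then compares this branch with a uniformly random one, and treats the latter with Hecke operators on a congruence cover. In \cite{hille} the comparison comes from the prime divisors of $2\times 2$ determinants, as in Gallagher's larger sieve \cite{gall}. For $n\geq 3$ this only shows that $\bk$ occupies about $p$ of the roughly $p^{n-1}$ points of $\PP^{n-1}(\FF_p)$, which is far too few. Our main new step, in \S\ref{s:escape}, uses $n-1$ further primes to move $\bk$ off every hypersurface of very large degree. The determinant method then spreads $\bk$ over $\PP^{n-1}(\FF_p)$ in \S\ref{s:det}.

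\section{Successive minima and congruence sublattices}\label{s:gn}

Throughout the paper, implied constants may depend on $n$, and $\|\cdot\|$ also denotes the operator norm on matrices. We refer to Cassels \cite[Ch.~V and VIII]{cassels} for the following facts. A lattice $\Lambda\subset\RR^n$ of rank $n$ satisfies
\begin{equation}\label{eq:mink}
s_1(\Lambda)\cdots s_n(\Lambda)\asymp\det(\Lambda)\quad\text{and}\quad s_1(\Lambda^*)s_n(\Lambda)\asymp 1 .
\end{equation}
It has a basis of vectors of length $O(s_n(\Lambda))$, whence
\begin{equation}\label{eq:count}
\#\{\bu\in\Lambda:\|\bu\|\leq R\}\ll\frac{(R+s_n(\Lambda))^n}{\det(\Lambda)} .
\end{equation}
For $R\geq 1$, a lattice $\Lambda\subset\RR^n$ of any rank has $O(R^n)$ vectors of length at most $Rs_1(\Lambda)$.

If $\bla\in\Lambda^*$ is primitive then $\Lambda(m)$ has index $m$ in $\Lambda$, and $\bla/m$ is a primitive vector of $\Lambda(m)^*=\Lambda^*+\ZZ\bla/m$. The sublattice attached to $\Lambda(m)$, $\bla/m$ and a modulus $l$ is $\Lambda(ml)$. We can already derive our result on horospheres.

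\begin{proof}[Deduction of Theorem \ref{t:kron} from Theorem \ref{t:main}]
Put $Q=M^{\nu+1/n}$. Let $\Lambda=\Gamma(\bxi,Q)^*$ and $\bla=(Q^{n-1},0,\dots,0)$. On separating the cases $\z=\mathbf{0}$, $0<\|\z\|\leq Q$ and $\|\z\|>Q$, we find that $s_1(\Lambda^*)\gg_\ve Q^{-\ve}$. Hence $s_n(\Lambda)\ll_\ve Q^\ve$. Moreover $\Lambda\cap\bla^\perp=\{0\}\times Q\ZZ^{n-1}$. Thus Theorem~\ref{t:main} applies with $\theta M$ in place of $M$, for any fixed $\theta\in(0,1]$. Since duality preserves $\mu$, the lattices $[\Lambda(m)^*]$ equidistribute as $m/M$ runs over any fixed subinterval of $(0,1]$. Finally,
$$
\Gamma(m\bxi,M^\nu)=\left[\diag(m/M,1,\dots,1)\Lambda(m)^*\right],
$$
and the result follows on splitting the range of $m/M$ into short intervals.
\end{proof}

The next result says that short bases for different congruence sublattices can rarely move a rational subspace in the same way. It is uniform in the subspaces.

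\begin{lemma}\label{lem:linear}
Let $R\geq 2$ and let $P$ be large, with $RP^{1/n}\leq P$. Let $\bk\in\ZZ^n$ be primitive, and assume that $\bk.\z$ is non-zero and has at most $R$ prime divisors whenever $\z\in\ZZ^n$ and $0<\|\z\|\leq P^{n+1}$. Let $\mathcal Q$ be a set of primes. For $p\in\mathcal Q$, let $U_p$ be a basis matrix for $\{\z\in\ZZ^n:p\mid\bk.\z\}$ such that
$$
\|U_p\|\leq RP^{1/n}\quad\text{and}\quad\|U_p^{-1}\|\leq RP^{-1/n}.
$$
If there are non-zero proper subspaces $W,W'\subset\QQ^n$ with $U_pW=W'$ for all $p\in\mathcal Q$, then $\#\mathcal Q\leq R^{O(1)}P^{1-1/n}$.
\end{lemma}

\begin{proof}
Write $W_\ZZ=W\cap\ZZ^n$, and similarly for other subspaces. The matrix $U_p$ induces injections $W_\ZZ\to W'_\ZZ$ and $\ZZ^n/W_\ZZ\to\ZZ^n/W'_\ZZ$, whose indices have product $|\det U_p|=p$. So one of them is an isomorphism.

Consider the primes for which the first map is an isomorphism. Let $\bw'$ be a shortest non-zero vector of $W'_\ZZ$. Then $\|\bw'\|\leq\|U_p\|s_1(W_\ZZ)$, so that $U_p^{-1}\bw'$ is a vector of $W_\ZZ$ of length at most $R^2s_1(W_\ZZ)$. It therefore takes $O(R^{2n})$ values. Restrict to the primes giving one particular value. The equations $(U_p-U_{p'})\z=\mathbf{0}$, for all pairs of these primes, have a common non-zero solution. By Cramer's rule they have one with $\z\in\ZZ^n$ and $\|\z\|\ll P^{n-1}$. The vector $\z'=U_p\z$ is independent of $p$ and satisfies $0<\|\z'\|\ll P^n$. All of our primes divide $\bk.\z'$, so there are at most $R$ of them.

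For the remaining primes the dual map $U_p^\tp:(W'^\perp)_\ZZ\to(W^\perp)_\ZZ$ is an isomorphism. Now let $\bw'$ be a shortest non-zero vector of $(W'^\perp)_\ZZ$. As before, $U_p^\tp\bw'$ takes $O(R^{2n})$ values. Once this value is fixed, the first column $\z$ of $U_p$ lies on a fixed affine hyperplane, since $\bw'.\z$ is known. This leaves $O((RP^{1/n})^{n-1})$ choices for $\z$. Each one is non-zero and arises from at most $R$ primes, because $p\mid\bk.\z$.
\end{proof}

\section{Tangent lattices on toric varieties}\label{s:toric}

In this section we deduce Theorem \ref{t:toric} from Theorem \ref{t:main}. Implied constants may depend on $V$ and its metric.

Let $\cA$ be the set of $\x\in\NN^r$ such that, for every prime $p$, the vectors $\bv_i$ with $p\mid x_i$ are the generators of a cone of the fan. Since the fan is smooth and complete, each element of $\ZZ^n$ is uniquely a positive integral combination of the generators of one cone. Apply this to $\ord_p(t)\in\ZZ^n$, for $t\in V^\circ(\QQ)=(\QQ^*)^n$. We obtain the usual torsor parametrisation (cf.\ Salberger \cite{sal}), according to which $t$ can be written uniquely as
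\begin{equation}\label{eq:param}
t=\bsi\exp\left(\bv_1\log x_1+\dots+\bv_r\log x_r\right),
\end{equation}
with $\bsi\in\{\pm1\}^n$ and $\x\in\cA$. Here the exponential and the product are taken coordinatewise. For any $\x\in\NN^r$, put
$$
\Lambda_\x=\{\bu\in\ZZ^n: x_i\mid\bu.\bv_i\text{ for $1\leq i\leq r$}\}.
$$
We identify the cotangent spaces of $V^\circ(\RR)$ with $\RR^n$ through $\bu\mapsto\sum u_j\,\d t_j/t_j$. The metric then takes the form $\bu\mapsto\|g(t)\bu\|$, for a continuous map $g:V^\circ(\RR)\to\GL_n(\RR)$. Put $w(t)=|\det g(t)|$.

\begin{lemma}\label{lem:cot}
If $t$ is given by \eqref{eq:param}, then $\cT_t^*$ is isometric to $g(t)\Lambda_\x$ and $\det(\Lambda_\x)=x_1\cdots x_r$. In particular $H(t)=w(t)x_1\cdots x_r$. Moreover, there exists $c_0>0$ such that $w(\bsi e^{\z})\gg e^{c_0\|\z\|}$ for all $\z\in\RR^n$.
\end{lemma}

\begin{proof}
Let $p$ be a prime. After relabelling, $\ord_p(t)$ lies in the maximal cone generated by $\bv_1,\dots,\bv_n$, and then $p\nmid x_i$ for $i>n$. Let $\bu_1,\dots,\bu_n$ be the dual basis. The monomials $y_i=t^{\bu_i}$ are coordinates on an affine space over $\ZZ$ that is open in $V$, and $\ord_p(y_i)=\ord_p(x_i)$. Hence $\cT_t^*\otimes\ZZ_p$ is spanned by the covectors $\d y_i=y_i\bu_i$. This is $\Lambda_\x\otimes\ZZ_p$, and its index in $\ZZ_p^n$ is the $p$-part of $x_1\cdots x_r$.

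For the last part, choose the cone so that $-\z=a_1\bv_1+\dots+a_n\bv_n$ with $a_i\geq0$. At the point $\bsi e^\z$ we have $|y_i|=e^{-a_i}\leq1$, so that $\d y_1\wedge\dots\wedge\d y_n$ has norm of order $1$, by compactness. Thus $w(\bsi e^\z)\asymp e^{a_1+\dots+a_n}$.
\end{proof}

Browning and Sawin \cite{BS} bound the number of points with a skew tangent lattice on a hypersurface by counting points on the total space of a bundle. We shall verify \eqref{eq:hyp} with the same device, applied to the cotangent bundle. For non-zero $\bu\in\ZZ^n$, let $W(\bu)\in\cW\cup\{0\}$ be the span of those $\bv_i$ that are orthogonal to $\bu$.

\begin{lemma}\label{lem:first}
Let $\bal$ lie in a bounded subset of $\RR_{>0}^r$, put $Y=B^{|\bal|/n}$ and let $0<\rho\leq B$. Let $W\in\cW\cup\{0\}$. The number of pairs $(\x,\bu)$ such that $x_i\leq B^{\alpha_i}$ for all $i$, with $\bu\in\Lambda_\x$, $0<\|\bu\|\leq\rho Y$ and $W(\bu)=W$, is
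$$
O_\ve\left(\rho^{n-\dim W}Y^nB^{\ve-\psi_W(\bal)}\right).
$$
\end{lemma}

\begin{proof}
There are $O((\rho Y)^{n-\dim W})$ choices for $\bu$, since $\bu\in W^\perp$. If $\bv_i\notin W$ then $x_i$ divides the non-zero integer $\bu.\bv_i$, and so it takes $O_\ve(B^{\ve/r})$ values. If $\bv_i\in W$ then $x_i$ takes at most $B^{\alpha_i}$ values.
\end{proof}

\begin{lemma}\label{lem:box}
Let $\phi:\cL_n\to\RR$ be smooth and compactly supported. Then
$$
\sum_{\substack{\x\in\cA\\ x_i\leq B^{\alpha_i}}}\left(\phi([g\Lambda_\x])-\int_{\cL_n}\phi\,\d\mu\right)=o(B^{|\bal|}),
$$
as $B\to\infty$, uniformly for $\bal$ in a compact set of stable points of $\RR_{>0}^r$ and $g$ in a compact subset of $\GL_n(\RR)$.
\end{lemma}

\begin{proof}
Put $M=B^{\alpha_1}$ and $Y=B^{|\bal|/n}$, and let $\delta>0$ be small in terms of the compact set containing $\bal$. We fix $\x'=(1,x_2,\dots,x_r)$ and sum over $x_1$. We claim that, apart from a proportion $o(1)$ of all $\x'$ with $x_i\leq B^{\alpha_i}$, the lattice $\Lambda'=\Lambda_{\x'}$ satisfies
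\begin{equation}\label{eq:two}
s_1(\Lambda'\cap\bv_1^\perp)>YB^{\delta}\quad\text{and}\quad s_n(\Lambda')\ll YB^{-\delta}.
\end{equation}
A non-zero vector $\bu\in\Lambda'\cap\bv_1^\perp$ has $W(\bu)\neq0$ and belongs to $\Lambda_\x$ for every $x_1$. So the first inequality follows from Lemma \ref{lem:first} with $\rho=B^\delta$, since $\bal$ is stable. For the second, replace $\alpha_1$ by $\alpha_1-2n\delta$. This preserves positivity and stability, and it replaces $Y$ by $Y'=YB^{-2\delta}$. Apply Lemma \ref{lem:first} with $\rho=B^{-\delta/n}$. For almost all $\x'$ we obtain some $x_1\leq MB^{-2n\delta}$ with $s_1(\Lambda_\x)>\rho Y'$. Since $\det(\Lambda_\x)\leq Y'^n$, it follows from \eqref{eq:mink} that
$$
s_n(\Lambda')\leq s_n(\Lambda_\x)\ll\rho^{1-n}Y'\leq YB^{-\delta},
$$
as claimed.

We may also assume that $x_i\geq B^{\alpha_i}/\log B$ for $i\geq2$, and that $\x'\in\cA$, since otherwise no $x_1$ is allowed. Then $\det(\Lambda')^{1/n}=YM^{-1/n}B^{o(1)}$. Let $h$ be the product of the primes $p$ for which $\{\bv_1\}\cup\{\bv_i:i\geq2,~p\mid x_i\}$ is not the set of generators of a cone. Then $h\mid x_2\cdots x_r$, and $\x\in\cA$ if and only if $\gcd(x_1,h)=1$.

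Write $\bv_1.\Lambda'=e\ZZ$ with $e\in\NN$. The index of $\Lambda_\x$ in $\Lambda'$ is $x_1/\gcd(x_1,e)$. When $\x\in\cA$ this index is $x_1$, by Lemma \ref{lem:cot}, so that $\gcd(x_1,e)=1$. Hence $\Lambda_\x=\Lambda'(x_1)$, formed with respect to the primitive vector $\bv_1/e\in\Lambda'^*$. We now apply Theorem \ref{t:main} to $[g\Lambda']$ and the corresponding dual vector, which has length $O(Y)$. Its hypotheses follow from \eqref{eq:two}, with a smaller $\delta$, and so the sum over $x_1$ is $o(M)$.
\end{proof}

The Fano hypothesis is used only in the first part of the next result.

\begin{lemma}\label{lem:fano}
If $V$ is Fano then almost every point of $\Delta$ is stable or unstable. For any $V$, we have $\kappa(V)=1$ if and only if $V=\PP^n$.
\end{lemma}

\begin{proof}
When $V=\PP^n$ the only point of $\Delta$ has $\alpha_i=1/(n+1)$ for all $i$, and it is stable. Assume from now on that $V\neq\PP^n$, so that $r\geq n+2$.

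Suppose that $V$ is Fano and that the first assertion fails. Then there is a set $E\subset\Delta$ of positive measure on which all of the functions $\psi_{W'}$ are non-negative and one of them, $\psi_W$ say, vanishes. As the fan is complete, $\Delta$ has a point with positive coordinates, and so it spans the kernel of $\bal\mapsto\sum\alpha_i\bv_i$. Thus $\psi_W$ vanishes on this kernel. Hence there is a linear form taking the value $k/n-1$ at each $\bv_i\in W$ and the value $k/n$ at each $\bv_i\notin W$, where $k=\dim W$.

Since $V$ is Fano, the $\bv_i$ are the vertices of a polytope whose proper faces generate the cones of the fan. Each of the two sets of vertices just described is the vertex set of a proper face, and so it is linearly independent. In particular $\psi_W$ is the sum of the $k$ functions $\psi_{\QQ\bv_i}$ with $\bv_i\in W$, and these all vanish on $E$. Repeating the argument with $W=\QQ\bv_i$, we find that the other $r-1$ generators are linearly independent. This contradicts $r\geq n+2$.

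For the second assertion, Batyrev \cite[Prop.~3.2]{bat} shows that there is a set of $s+1\geq 2$ generators with sum zero, every proper subset of which generates a cone of the fan. We have $s<n$, since otherwise these cones cover $\RR^n$ and $V=\PP^n$. The point of $\Delta$ with weight $1/(s+1)$ on each of these generators has $\psi_W=s/n-1<0$, where $W$ is their span. All nearby points are unstable as well.
\end{proof}

\begin{example}
Let $V$ be the blow-up of $\PP^n$ at a point, with generators $\be_1,\dots,\be_n$ and $\pm(\be_1+\dots+\be_n)$. A point of $\Delta$ gives a common weight $s\in[0,1/(n+1)]$ to the $\be_i$, and total weight $1-ns$ to the remaining line. It is stable precisely when $1-ns<1/n$, and so $\kappa(V)=1/n^2$.

The del Pezzo surface of degree $6$ has generators $\pm\be_1,\pm\be_2,\pm(\be_1+\be_2)$. Let $a,b,c$ be the total weights on the three lines, so that $a+b+c=1$. Stability means that $a,b,c<1/2$. With suitable signs, the difference between the weights of opposite generators is the same for all three lines, and it can be any number of modulus at most $\min\{a,b,c\}$. Hence $(a,b,c)$ has density proportional to $\min\{a,b,c\}$. If the triangle is given area $1$, this function has integral $\int_0^{1/3}(1-3s)^2\d s=1/9$, of which the region $a>1/2$ contributes $\int_0^{1/4}(1/2-2s)^2\d s=1/48$. Thus $\kappa(V)=1-27/48=7/16$.
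\end{example}

\begin{proof}[Deduction of Theorem \ref{t:toric} from Theorem \ref{t:main}]
By duality, Lemma \ref{lem:cot} and approximation, it suffices to treat the sum of $\phi([g(t)\Lambda_\x])$ for smooth $\phi$ of compact support. Put $b=r-n-1=\dim\Delta$. The map $\y\mapsto(\sum y_i\bv_i,|\y|)$ from $\RR^r$ to $\RR^{n+1}$ is onto, and we fix a linear section $\ell$. Write
$$
(\log x_1,\dots,\log x_r)=\bal\log B+\ell(\z,\tau),
$$
with $\bal$ in the affine hull of $\Delta$. In these coordinates
$$
t=\bsi e^\z,\qquad H(t)=Be^\tau w(\bsi e^\z),\qquad \d\x=c_1B(\log B)^be^\tau\,\d\bal\,\d\z\,\d\tau,
$$
for a constant $c_1>0$. If $H(t)\leq B$ then Lemma \ref{lem:cot} gives $\tau\leq-c_0\|\z\|+O(1)$, and $e^\tau$ is integrable over this region. We also have $\bal=O(1)$, since $1\leq x_i\ll B$.

Let $\ve>0$. To bound a number of integer points by a volume, we replace $\x$ by the cube $\x+[0,1)^r$. This changes $(\z,\tau)$ by $O(1)$ and $\bal$ by $O(1/\log B)$. Hence the points with $\|(\z,\tau)\|>R$ contribute $O(\ve B(\log B)^b)$, if $R$ is large in terms of $\ve$. For the other points, $\bal$ is within $o(1)$ of $\Delta$. By Lemma~\ref{lem:fano} or by assumption, we can choose finite unions $\Delta_{\mathrm s},\Delta_{\mathrm u}$ of closed polytopes in $\Delta\cap\RR_{>0}^r$, consisting of stable and unstable points respectively, which together omit at most $\ve$ of the volume of $\Delta$. The points with $\bal\notin\Delta_{\mathrm s}\cup\Delta_{\mathrm u}$ also contribute $O(\ve B(\log B)^b)$.

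For each $\bsi$, cover what remains by boxes $X_i<x_i\leq e^\eta X_i$ with $\log X_i\in\eta\ZZ$, where $\eta>0$ is small and fixed. All of the $X_i$ tend to infinity with $B$. The condition at $p$ in the definition of $\cA$ depends only on $\x\bmod p$, and it can fail only if $p$ divides two coordinates. The latter happens for a proportion $O_\eta(p^{-2})$ of a box, uniformly in $p$. By the Chinese remainder theorem, $\cA$ therefore has density $\mathfrak S+o(1)$ in each box, where $\mathfrak S>0$ is the product of the local densities. The variation of $g(t)$ on a box, and the proportion of the volume in boxes that meet the boundary of our region, both tend to $0$ as $B\to\infty$ and then $\eta\to0$.

On a box coming from $\Delta_{\mathrm s}$ we freeze $g(t)$ and apply Lemma \ref{lem:box} to the $2^r$ corners. Up to the error from freezing, the average of $\phi([g(t)\Lambda_\x])$ over the points of $\cA$ in the box is $\int\phi\,\d\mu+o(1)$. On a box coming from $\Delta_{\mathrm u}$ there exists $W\in\cW$ such that $\psi_W(\bal)$ is negative and bounded away from $0$. The lattice $\Lambda_\x\cap W^\perp$ has determinant $O(\prod_{\bv_i\notin W}x_i)$, and so Minkowski's theorem gives
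$$
s_1([\Lambda_\x])\ll_R B^{\psi_W(\bal)/(n-\dim W)}.
$$
Thus $\phi([g(t)\Lambda_\x])=0$ on these boxes when $B$ is large.

Let $B\to\infty$, then $\eta\to0$, and then $\ve\to0$. We conclude that
$$
\frac{1}{B(\log B)^b}\sum_{H(t)\leq B}\phi([g(t)\Lambda_\x])\longrightarrow c_2\,\kappa(V)\int_{\cL_n}\phi\,\d\mu,
$$
where
$$
c_2=c_1\mathfrak S\vol(\Delta)\sum_{\bsi}\int_{\RR^n}\frac{\d\z}{w(\bsi e^\z)}.
$$
The same calculation with no test function gives $N_V(B)\sim c_2B(\log B)^b$, and the theorem follows.
\end{proof}

\section{Extraction of prime factors}\label{s:primes}

The rest of the paper is devoted to Theorem \ref{t:main}. From now on implied constants may depend on $n,C,\delta$ and $\phi$. We let $T$ be an integer that is large in terms of these, and we put
$$
S=e^T .
$$
For any lattice $\Gamma$ of rank $n$, write $f(\Gamma)=\phi([\Gamma])-\int\phi\,\d\mu$. After scaling $\phi$ we have
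\begin{equation}\label{eq:lip}
|f|\leq1\quad\text{and}\quad f(g\Gamma)-f(\Gamma)\ll\|g-1\|\quad\text{for $g\in\SL_n(\RR)$}.
\end{equation}

\begin{definition}
A lattice $\Gamma$ is {\em balanced} if $s_1([\Gamma])\geq S^{-2}$. A {\em block} at $P$ is a set of at least $P/S$ primes in the interval $(P,2P]$.
\end{definition}

The heart of the matter is the following estimate for moduli with $n+1$ prime factors of very different sizes. Its proof will be completed in \S\ref{s:hecke}.

\begin{lemma}\label{lem:key}
For $1\leq j\leq n+1$ let $\cP_j$ be a block at $P_j$, where
\begin{equation}\label{eq:scales}
\log P_1\leq S,\qquad\log P_j\geq T^{10}\log P_{j+1}~\text{ for $j\leq n$},\qquad\log P_{n+1}\geq T^{10}.
\end{equation}
Let $\Lambda\in\cL_n$ be balanced and let $\bla\in\Lambda^*$ be primitive, with $\log\|\bla\|\leq S$ and $s_1(\Lambda\cap\bla^\perp)\geq P_1^T$. If $p_j\in\cP_j$ are chosen uniformly and independently, then
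$$
\EE f(\Lambda(p_1\cdots p_{n+1}))\ll\frac1T .
$$
\end{lemma}

\begin{proof}[Deduction of Theorem \ref{t:main} from Lemma \ref{lem:key}]
We may assume that $M$ is large. Take $T=\lfloor(\log M)^{1/(11n+13)}\rfloor$. For $1\leq j\leq n+1$, let $I_j$ be the set of primes $p\nmid h$ such that
$$
T^{11(n+2-j)-1}<\log p\leq T^{11(n+2-j)}.
$$
Since $h$ has $T^{O(1)}$ prime divisors, we have $L_j=\sum_{p\in I_j}1/p=\log T+O(1)$. For $p_j\in I_j$, both $p_1^T$ and $d=p_1\cdots p_{n+1}$ are at most $M^{1/T}$. Let $\omega_j(m)$ be the number of prime divisors of $m$ in $I_j$, and put $\varpi(m)=\prod_j\omega_j(m)/L_j$. Expanding the products gives
$$
\sum_{m\leq M}\varpi(m)=M+O(M^{1/2})\quad\text{and}\quad\sum_{m\leq M}\varpi(m)^2\leq M\prod_j(1+L_j^{-1}).
$$
Hence $\sum_{m\leq M}|\varpi(m)-1|\ll M/\sqrt{\log T}$. As $\log T\asymp\log\log M$, it suffices to bound
\begin{equation}\label{eq:TK}
\frac{1}{L_1\cdots L_{n+1}}\sum_{p_1\in I_1}\dots\sum_{p_{n+1}\in I_{n+1}}~\sum_{\substack{l\leq M/d\\ \gcd(l,h)=1}}f(\Lambda(ld)).
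\end{equation}

Split each $I_j$ according to intervals $(P,e^{1/T}P]$. By the prime number theorem each piece is a block, and any choice of one block from each $I_j$ satisfies \eqref{eq:scales}. Fix such a choice and put $L=M/(P_1\cdots P_{n+1})$, so that $L\geq M^{1-1/T}$. We may replace the condition $l\leq M/d$ by $l\leq L$, at a cost of $O(L/T)$ in each inner sum.

Next we show that $\Lambda(l)$ is balanced for all but $O(LT^{-1/3})$ integers $l\leq L$. The number of $l$ with more than $\sqrt T$ prime factors, counted with multiplicity, is $O(LT^{-1/2}\log\log M)$, which is acceptable. If $\Lambda(l)$ is not balanced then $l\mid\bla.\bu$ for some $\bu\in\Lambda$ with $0<\|\bu\|\leq L^{1/n}S^{-2}$. By \eqref{eq:hyp} and \eqref{eq:count} there are $O(LS^{-2n})$ such vectors, and $\bla.\bu\neq0$ for each of them. The integer $\bla.\bu$ has $T^{O(1)}$ prime divisors, and so at most $T^{O(\sqrt T)}\leq S$ of its divisors have at most $\sqrt T$ prime factors. This proves the assertion.

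When $\Lambda(l)$ is balanced, Lemma \ref{lem:key} applies to the lattice $[\Lambda(l)]$ and the vector $l^{1/n-1}\bla$. Indeed, non-zero vectors of $[\Lambda(l)]\cap\bla^\perp$ have length at least $M^\delta\geq P_1^T$. The inner sum in \eqref{eq:TK} is therefore $O(LT^{-1/3})$ on average over our blocks. Since $L\ll M/d$, the whole of \eqref{eq:TK} is $O(MT^{-1/3})$.
\end{proof}

For the remainder of the paper we work under the hypotheses of Lemma~\ref{lem:key}. Put $m_j=p_1\cdots p_j$, so that $m_0=1$ and $m_j\leq P_1^2$. We say that $m_j$ is {\em good} if $\Lambda(m_i)$ is balanced for all $i\leq j$. For each good value $m$, \eqref{eq:mink} allows us to fix a basis matrix $g_m$ of $[\Lambda(m)]$ with $\|g_m\|\ll S^{2(n-1)}$. Since $|\det g_m|=1$, we then have
\begin{equation}\label{eq:g}
\|g_m\|\leq S^{2n^2}\quad\text{and}\quad\|g_m^{-1}\|\leq S^{2n^2}.
\end{equation}
The vector
$$
\bk_m=m^{1/n-1}g_m^\tp\bla
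$$
is a primitive element of $\ZZ^n$ with $\log\|\bk_m\|\leq2S$, and
\begin{equation}\label{eq:sub}
\Lambda(ml)=m^{1/n}g_m\{\z\in\ZZ^n:l\mid\bk_m.\z\}
\end{equation}
for all $l\in\NN$. If $\z\in\ZZ^n$ and $0<\|\z\|\leq P_1^{n+1}$, then $m^{1/n}g_m\z$ is a non-zero vector of $\Lambda$ that is shorter than $P_1^T$. Hence, for such $\z$,
\begin{equation}\label{eq:norel}
\text{$\bk_m.\z$ is non-zero and has $O(S)$ prime divisors.}
\end{equation}

\begin{lemma}\label{lem:good}
The integer $m_{n-1}$ is good with probability $1-O(1/S)$.
\end{lemma}

\begin{proof}
Fix a good value $m$ of $m_{j-1}$. If $p\in\cP_j$ and $\Lambda(mp)$ is not balanced, then $p\mid\bk_m.\z$ for some $\z\in\ZZ^n$ with $0<\|g_m\z\|\leq(2P_j)^{1/n}S^{-2}$. By \eqref{eq:count} there are $O(P_jS^{-2n})$ such $\z$, and \eqref{eq:norel} applies to each. So the proportion of these primes in $\cP_j$ is $O(S^{2-2n})$.
\end{proof}

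\section{Escape from subvarieties}\label{s:escape}

Our goal here is to show that $\bk_{m_{n-1}}$ is very unlikely to lie on any given hypersurface, even one of large degree. By a variety we mean an irreducible closed subvariety of $\PP^{n-1}$ over $\overline\QQ$. We shall use two standard facts. A variety of degree at most $D$ is the zero set of the forms of degree $D$ that vanish on it. Moreover, the degrees of the components of an intersection of two varieties add up to at most the product of their degrees \cite[Example~12.3.1]{fulton}.

Let $1\leq j\leq n-1$, put $P=P_j$ and fix a good value $m$ of $m_{j-1}$. For each $p\in\cP_j$ such that $mp$ is good, put
$$
U_p=p^{1/n}g_m^{-1}g_{mp}.
$$
By \eqref{eq:sub} this is a basis matrix for $\{\z\in\ZZ^n:p\mid\bk_m.\z\}$, and
\begin{equation}\label{eq:step}
U_p^\tp\bk_m=p\,\bk_{mp}.
\end{equation}
In view of \eqref{eq:g} and \eqref{eq:norel}, Lemma \ref{lem:linear} applies to these matrices with $R=S^{O(1)}$. We begin by extending that result from subspaces to varieties that are determined by their points of small height.

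\begin{definition}
Let $D\in\NN$. A variety $Z$ is {\em $D$-pinned} if $\deg Z\leq D$, and if a form of degree $D$ vanishes on $Z$ as soon as it vanishes at all points of $Z$ represented by vectors $\x\in\ZZ^n$ with $\log\|\x\|\leq2S$.
\end{definition}

\begin{lemma}\label{lem:stab}
Let $Z\neq\PP^{n-1}$ be a $D$-pinned variety and let $Z'$ be any variety. Then there are at most $(DS)^{O(1)}P^{1-1/n}$ primes $p\in\cP_j$ such that $mp$ is good and $U_p^\tp Z'=Z$.
\end{lemma}

\begin{proof}
We may assume that there is at least one such prime $p_0$. Write $I(Z)$ for the space of forms of degree $D$ vanishing on $Z$. In this proof, call an integer {\em small} if its modulus is at most $\exp((DS)^{O(1)})$. Since $Z$ is pinned, $I(Z)$ is the kernel of a matrix with $O(D^{n-1})$ columns and small integer entries. In particular $Z$ and $Z'$ are defined over $\QQ$.

Suppose first that $Z$ lies in a hyperplane or is a cone. Then the linear span or the vertex of $Z$, respectively, gives a non-zero proper subspace $Y\subset\QQ^n$. If $Y'$ is the corresponding subspace for $Z'$, then $U_p^\tp Y'=Y$ and so $U_pY^\perp=Y'^\perp$. The result now follows from Lemma \ref{lem:linear}.

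Assume from now on that neither is the case. For an $n\times n$ matrix $E$, put $\partial_EF=(E\x).\nabla F$. We claim that no $E$ with entries in $\overline\QQ$ satisfies
\begin{equation}\label{eq:idem}
E^2=E,\qquad\operatorname{tr}E=1,\qquad\partial_EI(Z)\subset I(Z).
\end{equation}
Otherwise we would have $\partial_E=x_1\partial/\partial x_1$ in suitable coordinates, and $I(Z)$ would be spanned by forms $x_1^eG(x_2,\dots,x_n)$. As $Z$ is not contained in $\{x_1=0\}$, it would be the common zero set of the forms $G$, and hence a cone.

On the other hand, we shall show that \eqref{eq:idem} can be solved modulo almost all of our primes. Choose $\gamma\in\GL_n(\ZZ)$ with $\gamma\bk_m=\be_1$ and $\log\|\gamma\|\ll S$, and put $d_p=\diag(p,1,\dots,1)$. Then $U_p\ZZ^n=\gamma^\tp d_p\ZZ^n$, so that $U_p^\tp=\gamma_pd_p\gamma$ for some $\gamma_p\in\GL_n(\ZZ)$. Thus
$$
Z=\gamma_pd_pZ'',\quad\text{where }Z''=\gamma Z'=\gamma(U_{p_0}^\tp)^{-1}Z .
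$$
The last expression shows that $I(Z'')$ consists of the forms vanishing at a set of integer points with $\log\|\x\|\ll S$. By Cramer's rule it has a basis $F_1,\dots,F_s$, with small integer coefficients, whose leading monomials in the lexicographic order with $x_1>\dots>x_n$ are distinct. This basis does not depend on $p$. We discard the $(DS)^{O(1)}$ primes that divide one of the leading coefficients.

Let $e_i$ be the degree of $F_i$ in $x_1$. The forms $p^{e_i}F_i(x_1/p,x_2,\dots,x_n)$ have integer coefficients and are a basis of $I(d_pZ'')$. Modulo $p$ they take the shape $x_1^{e_i}G_i(x_2,\dots,x_n)$ and still have distinct leading monomials. They therefore span the reduction of $I(d_pZ'')\cap\ZZ[\x]$, which is thus preserved by $x_1\partial/\partial x_1$. Changing coordinates by $\gamma_p$, we obtain a matrix $E_p$ over $\FF_p$, with $E_p^2=E_p$ and $\operatorname{tr}E_p=1$, such that $\partial_{E_p}$ preserves the reduction of $I(Z)\cap\ZZ[\x]$.

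Choose bases with small integer entries for $I(Z)$ and for the space of linear functionals that vanish on $I(Z)$. The last condition in \eqref{eq:idem} becomes a system of linear equations in $E$ with small integer coefficients, and we keep an equivalent subsystem of at most $n^2$ of them. Then \eqref{eq:idem} is a system of $O(1)$ equations of degree at most $2$ in $n^2$ unknowns. It has no solution over $\overline\QQ$, but it has the solution $E_p$ modulo $p$. By the effective Nullstellensatz \cite{kollar}, $1$ is a combination of these equations with polynomial coefficients of degree $O(1)$. By Cramer's rule, some small non-zero integer is such a combination over $\ZZ$. All of the remaining primes divide this integer, so there are only $(DS)^{O(1)}$ of them.
\end{proof}

We now let $m$ vary again and argue by induction on the dimension, intersecting distinct translates of a variety as in the escape argument of Eskin, Mozes and Oh \cite{EMO}. The matrix $U_p$ depends on $m$ in a way that we cannot control. The gaps in \eqref{eq:scales} allow us simply to sum over all of its possible values.

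\begin{lemma}\label{lem:escape}
Let $1\leq j\leq n-1$. There is a constant $a_j$, depending only on $n$ and $j$, such that
$$
\Prob\left(\text{$m_j$ is good and $\bk_{m_j}\in Z$}\right)\leq D^{a_j}P_j^{-1/(2n)}
$$
for all $D\in\NN$ and all varieties $Z$ with $\dim Z<j$ and $\deg Z\leq D$.
\end{lemma}

\begin{proof}
Put $P=P_j$. Let $\mathcal U$ be the set of non-singular integer matrices of norm at most $P$. It has $P^{O(1)}$ elements and contains every $U_p^\tp$, whatever the value of $m_{j-1}$.

We define a closed set $Z^\flat$ as follows. If $Z$ is $D$-pinned, then $Z^\flat$ is the union of the intersections of pairs of distinct varieties of the form $U^{-1}Z$, with $U\in\mathcal U$. If not, there is a form $F$ of degree $D$ that does not vanish on $Z$, but that vanishes at every $\bk_{m_j}$ lying on $Z$. In this case $Z^\flat$ is the union of the sets $U^{-1}(Z\cap\{F=0\})$.

In both cases $Z^\flat$ is a union of at most $P^{O(1)}D^2$ varieties of dimension less than $j-1$ and degree at most $D^2$. It is empty if $j=1$. For $j>1$, the induction hypothesis and \eqref{eq:scales} show that $m_{j-1}$ is good and $\bk_{m_{j-1}}\in Z^\flat$ with probability at most
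$$
P^{O(1)}D^{2+2a_{j-1}}P_{j-1}^{-1/(2n)}\leq D^{2+2a_{j-1}}P^{-1}.
$$

Now fix a good value $m$ of $m_{j-1}$ with $\bk_m\notin Z^\flat$. If $mp$ is good and $\bk_{mp}\in Z$, then $\bk_m\in(U_p^\tp)^{-1}Z$, by \eqref{eq:step}. The definition of $Z^\flat$ shows that $Z$ must be $D$-pinned, and that $Z'=(U_p^\tp)^{-1}Z$ is the same for all such $p$. By Lemma~\ref{lem:stab}, these primes make up a proportion at most $(DS)^{O(1)}P^{-1/n}$ of $\cP_j$. The result follows since $\log P\geq T^{10}$.
\end{proof}

Take $j=n-1$ and sum over the components of a hypersurface. It follows from \eqref{eq:scales} that
\begin{equation}\label{eq:generic}
\Prob\left(\text{$m_{n-1}$ is good and $F(\bk_{m_{n-1}})=0$}\right)\leq P_n^{-T^9},
\end{equation}
for every non-zero form $F$ of degree at most $2P_n$.

\section{Application of the determinant method}\label{s:det}

Helfgott and Venkatesh \cite{HV} and Walsh \cite{walsh} have shown that a set of integer points occupying few residue classes must concentrate on a hypersurface of low degree. We need a version of this principle for measures, in which the degree is as large as the primes. We derive it from the $p$-adic determinant estimate of Heath-Brown \cite{hb}, whose proof we include.

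\begin{lemma}\label{lem:det}
Let $\cP$ be a block at $P\geq2$. Let $\bk$ be a random primitive vector in $\ZZ^n$ with $\log\|\bk\|\leq2S$. Assume that $\Prob(F(\bk)=0)\leq P^{-4n}$ for every non-zero form $F$ of degree $\lceil P\rceil$. For $a\in\PP^{n-1}(\FF_p)$, let $\nu_p(a)$ be the probability that $\bk$ reduces to $a$. If $p\in\cP$ is uniform and independent of $\bk$, then
$$
\Prob\left(\nu_p(\bk\bmod p)>S^{3n}p^{1-n}\right)\ll\frac1S .
$$
\end{lemma}

\begin{proof}
Put $\theta=1/(n-1)$, and let $N\asymp P^{n-1}$ be the number of monomials of degree $\lceil P\rceil$ in $n$ variables. Take $N$ independent copies of $\bk$. Let $\mathfrak d$ be the determinant whose rows list the values of the monomials at these points. Given fewer than $N$ points, there is a non-zero form vanishing at all of them, and the next row can depend linearly on the previous ones only if this form vanishes at the next point. Thus $\Prob(\mathfrak d=0)\leq NP^{-4n}$. When $\mathfrak d\neq0$ we have $\log|\mathfrak d|\ll NPS$.

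Suppose that $l$ of the points have the same image in $\PP^{n-1}(\FF_p)$. After scaling by $p$-adic units and permuting the coordinates, they take the form $(1,\ba+p\y_i)$ with $\ba,\y_i\in\ZZ_p^{n-1}$. Expand the monomials in powers of $p\y_i$. By the Cauchy--Binet formula, every $l\times l$ minor of these rows is divisible by $p^e$, where $e$ is the least possible sum of the degrees of $l$ distinct monomials in $n-1$ variables. There are at most $(k+1)^{n-1}$ such monomials of degree at most $k$, and so
$$
e\geq\sum_{i\leq l}(i^\theta-1)\geq\tfrac12l^{1+\theta}-l .
$$
Let $N_{p,a}$ be the number of points reducing to $a\in\PP^{n-1}(\FF_p)$, and put
$$
X=\sum_{p\in\cP}\sum_a\left(\tfrac12N_{p,a}^{1+\theta}-N_{p,a}\right).
$$
If $\mathfrak d\neq0$, Laplace expansion gives $X\leq\sum_p\ord_p(\mathfrak d)\ll NPS$. We always have $X\leq PN^2$. Hence $\EE X\ll NPS+N^3P^{1-4n}\ll NPS$.

By Jensen's inequality, $\EE N_{p,a}^{1+\theta}\geq(N\nu_p(a))^{1+\theta}$. Since $N^\theta\gg P$, we obtain
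$$
\sum_{p\in\cP}\sum_a\nu_p(a)^{1+\theta}\ll S .
$$
As $\#\cP\geq P/S$, the expectation of $(p^{n-1}\nu_p(\bk\bmod p))^\theta$ is $O(S^2)$. We finish with Markov's inequality, noting that $3n\theta\geq3$.
\end{proof}

Next we pass from one prime to many. Put $K=T^4$. Choose $q_1,\dots,q_K\in\cP_n$ and $q_{K+1},\dots,q_{2K}\in\cP_{n+1}$ uniformly, independently of each other and of $m_{n-1}$. Write $\bq=(q_1,\dots,q_{2K})$ and
$$
\Omega(\bq)=\prod_{i=1}^{2K}\PP^{n-1}(\FF_{q_i}).
$$

\begin{lemma}\label{lem:joint}
For each $\bq$, let $\mathcal B(\bq)\subset\Omega(\bq)$ be a set of density at most $\beta$. Then the probability that $m_{n-1}$ is good and $\bk_{m_{n-1}}$ reduces to a point of $\mathcal B(\bq)$ is
$$
O\left(KS^{-1}+S^{7nK}\beta\right).
$$
\end{lemma}

\begin{proof}
We condition throughout on $m_{n-1}$ being good. By Lemma \ref{lem:good}, this at most doubles the bound in \eqref{eq:generic}. Write $\bk=\bk_{m_{n-1}}$. Given $q_1,\dots,q_i$, divide the values of $\bk$ into classes according to their image in $\prod_{l\leq i}\PP^{n-1}(\FF_{q_l})$. Let $w_i$ be the probability of the class containing $\bk$, so that $w_0=1$.

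There are at most $P_n^{2nK}$ classes. So the event $w_i<P_n^{-3nK}$ has probability at most $P_n^{-nK}\leq1/S$. Conditionally on any other class, a non-zero form of degree at most $2P_n$ vanishes at $\bk$ with probability at most
$$
2P_n^{3nK-T^9}\leq P_n^{-4n}\leq P_{n+1}^{-4n}.
$$
We may therefore apply Lemma \ref{lem:det} to the conditional distribution and the prime $q_{i+1}$. It shows that $w_{i+1}\leq S^{3n}q_{i+1}^{1-n}w_i$, except with probability $O(1/S)$. Outside an event of probability $O(K/S)$, we thus have
$$
w_{2K}\leq\prod_{i=1}^{2K}S^{3n}q_i^{1-n}\leq\frac{S^{7nK}}{\#\Omega(\bq)} .
$$
For each $\bq$, the classes in $\mathcal B(\bq)$ that satisfy this bound have total probability at most $S^{7nK}\beta$.
\end{proof}

\section{Treatment of the last two primes}\label{s:hecke}

The loss in Lemma \ref{lem:joint} is exponential in $K$. We shall overcome it with a saving that is exponential in the number $K^2$ of pairs of primes.

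For a prime $q$, let $\mathcal Y_q$ be the space of triples $(\Gamma,\Gamma_2,\Gamma_2')$, where $\Gamma\in\cL_n$ and $\Gamma_2,\Gamma_2'$ are distinct sublattices of index $q$. Since $\SL_n(\ZZ)$ acts doubly transitively on the hyperplanes in $\FF_q^n$, this is the quotient of $\SL_n(\RR)$ by a congruence subgroup of level $q$. It covers $\cL_n$ with degree at most $q^{2n}$, and we give it the invariant probability measure. For a prime $p\neq q$ and a function $\Psi$ on $\mathcal Y_q$, let $\mathsf T_p\Psi(\Gamma,\Gamma_2,\Gamma_2')$ be the average of $\Psi$ over the triples
$$
p^{-1/n}(\Gamma_1,\Gamma_1\cap\Gamma_2,\Gamma_1\cap\Gamma_2'),
$$
where $\Gamma_1\subset\Gamma$ has index $p$. We define $\mathsf T_p$ on $\cL_n$ in the same way. On either space, we have
\begin{equation}\label{eq:gap}
\|\mathsf T_p\Psi\|_2\ll p^{-1/5}\|\Psi\|_2\quad\text{if $\textstyle\int\Psi=0$},
\end{equation}
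with an implied constant depending only on $n$.

This is a weak form of a theorem of Clozel, Oh and Ullmo \cite[Thm.~1.1]{COU}, and we recall why it is uniform in $q$. The operator $\mathsf T_p^*\mathsf T_p$ is within $O(1/p)$ in norm of the normalised Hecke operator of $a=\diag(p,1,\dots,1,p^{-1})\in\SL_n(\QQ_p)$. By strong approximation, $\Psi$ is an $\SL_n(\ZZ_p)$-invariant vector in the orthogonal complement of the constants in $L^2(\SL_n(\QQ)\backslash\SL_n(\mathbf A_\QQ))$. For every unit vector of this kind the matrix coefficient at $a$ is $O_\ve(p^{-1/2+\ve})$. This follows from Oh \cite{oh} when $n\geq3$, and from the Gelbart--Jacquet bound \cite{GJ} when $n=2$. Only the action of $\SL_n(\QQ_p)$ is involved.

\begin{lemma}\label{lem:bilinear}
Let $\Gamma\in\cL_n$ be balanced, and let $p\in\cP_n$ and $q\in\cP_{n+1}$. Let $\Gamma_1,\Gamma_2\subset\Gamma$ be independent uniformly random sublattices of index $p$ and $q$, respectively. Then
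$$
\EE\,\chi_1(\Gamma_1)\chi_2(\Gamma_2)f(\Gamma_1\cap\Gamma_2)\ll q^{-1/5},
$$
for any functions $\chi_1,\chi_2$ bounded by $1$.
\end{lemma}

\begin{proof}
Put $\Psi(\Gamma,\Gamma_2,\Gamma_2')=f(\Gamma_2)f(\Gamma_2')$. By Cauchy--Schwarz, the square of our expectation is at most
$$
\max_y|\mathsf T_p\Psi(y)|+O(1/q),
$$
where $y$ runs over the points of $\mathcal Y_q$ above $\Gamma$ and the error term accounts for $\Gamma_2=\Gamma_2'$. By \eqref{eq:gap} on $\cL_n$, we have
$$
\int_{\mathcal Y_q}\Psi=\int_{\cL_n}(\mathsf T_qf)^2\d\mu+O(1/q)\ll q^{-2/5}.
$$

Let $\mathcal N=\{g\in\SL_n(\RR):\|g-1\|\leq1/q\}$. Like any balanced lattice in $\cL_n$, the lattice $\Gamma$ has a basis matrix $A$ with $\|A^{\pm1}\|\leq S^{2n^2}$. If $g,g'\in\mathcal N$ and $g\Gamma=g'\Gamma$, then $A^{-1}g^{-1}g'A$ is an integer matrix within $S^{O(1)}/q$ of the identity, whence $g=g'$. So the set $\mathcal Ny$ has measure $\gg q^{1-n^2-2n}$. Since $\mathsf T_p$ commutes with $\SL_n(\RR)$, it follows from \eqref{eq:lip} that $\mathsf T_p\Psi$ varies by $O(1/q)$ on this set. Averaging over it and using \eqref{eq:gap} on $\mathcal Y_q$, we get
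$$
\mathsf T_p\Psi(y)-\int_{\mathcal Y_q}\Psi\ll\frac1q+q^{n^2}p^{-1/5}\ll\frac1q,
$$
by \eqref{eq:scales}. The lemma follows.
\end{proof}

We are now ready to prove Lemma \ref{lem:key}. By \eqref{eq:g} we can choose a set $\mathcal G$ of $S^{O(1)}$ of the matrices $g_m$, where $m$ runs over the good values of $m_{n-1}$, such that each of these $g_m$ satisfies $\|g_mg^{-1}-1\|\leq1/S$ for some $g\in\mathcal G$. Given $g\in\mathcal G$, a tuple $\bq$ and $\ba=(a_1,\dots,a_{2K})\in\Omega(\bq)$, put
$$
X_{i,j}=f\left(g\{\z\in\ZZ^n:a_i.\z\equiv0\bmod q_i,~a_j.\z\equiv0\bmod q_j\}\right),
$$
for $1\leq i\leq K<j\leq2K$. Let $\overline X(g,\ba)$ be the mean of these $K^2$ numbers.

Suppose for the moment that $\ba$ is uniformly distributed on $\Omega(\bq)$, and consider a non-empty product of distinct $X_{i,j}$. Select one of its factors $X_{i,j}$ and fix all coordinates of $\ba$ other than $a_i$ and $a_j$. Every other factor then depends on at most one of $a_i,a_j$. Hence Lemma \ref{lem:bilinear} shows that the product has expectation $O(P_{n+1}^{-1/5})$. Since $K^2=T^8$ and $\log P_{n+1}\geq T^{10}$, it follows that
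$$
\EE\prod_{i,j}\left(1\pm\frac{X_{i,j}}{T}\right)=1+O\left(2^{K^2}P_{n+1}^{-1/5}\right)\leq2,
$$
for either choice of sign. We have $1+x\geq e^{x-x^2}$ for $|x|\leq1/2$. So if $\pm\overline X(g,\ba)>2/T$, then the product is at least $\exp(K^2/T^2)=\exp(T^6)$. Thus the set
$$
\mathcal B(\bq)=\left\{\ba\in\Omega(\bq):|\overline X(g,\ba)|>2/T\text{ for some $g\in\mathcal G$}\right\}
$$
has density at most $\beta=S^{O(1)}\exp(-T^6)$.

Now $S^{7nK}=\exp(7nT^5)$, so that $S^{7nK}\beta\leq1/S$. By Lemmas \ref{lem:good} and \ref{lem:joint}, with probability $1-O(K/S)$ the integer $m=m_{n-1}$ is good and the image $\ba$ of $\bk_m$ lies outside $\mathcal B(\bq)$. When this happens, \eqref{eq:lip} and \eqref{eq:sub} yield
$$
\frac{1}{K^2}\sum_{i\leq K<j}f(\Lambda(mq_iq_j))=\overline X(g,\ba)+O(1/S)\ll\frac1T,
$$
where $g\in\mathcal G$ is close to $g_m$. The left hand side is always bounded by $1$, and so its expectation is $O(1/T+K/S)=O(1/T)$. Finally, each product $m_{n-1}q_iq_j$ has the same distribution as $p_1\cdots p_{n+1}$. This proves Lemma~\ref{lem:key}, and with it Theorems \ref{t:toric}, \ref{t:main} and \ref{t:kron}.

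\end{document}
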